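\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\tilde{\widetilde}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\length}{\operatorname{length}}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}

\newcommand{\calE}{{\mathcal E}}
\newcommand{\calJ}{{\mathcal J}}
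\newcommand{\calO}{{\mathcal O}}

\newcommand{\fraka}{{\mathfrak a}}
\newcommand{\frakb}{{\mathfrak b}}
\newcommand{\frakc}{{\mathfrak c}}
\newcommand{\frakg}{{\mathfrak g}}
\newcommand{\frakm}{{\mathfrak m}}
\newcommand{\frakp}{{\mathfrak p}}
\newcommand{\frakq}{{\mathfrak q}}

\begin{document}

\title{Local Cohomology, Finite Extensions, and Multiplier Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which elements of the top local cohomology of a normal local domain containing $\QQ$ are killed, in finite extensions, by elements of arbitrarily small order: they are those orthogonal to the multiplier module. It follows that multiplier ideals can be computed from finite extensions alone, and that a ring is of klt type if and only if every element of sufficiently small order in a finite extension generates a free direct summand. No $\QQ$-Gorenstein hypothesis is needed. After giving examples, we construct the annihilators and prove the matching lower bound. We then show that dagger closure does not depend on the valuation, in equal characteristic zero or in mixed characteristic, and that in equal characteristic zero it is persistent and has test elements.
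\end{abstract}

\maketitle

\section{Almost zero classes and multiplier ideals}

Elements of small order in integral extensions were used by Hochster and Huneke \cite{HH} to describe tight closure, and by Heitmann \cite{He} to prove the Direct Summand Conjecture in dimension three. Roberts, Singh, and Srinivas \cite{RSS} discovered that such elements can annihilate local cohomology in characteristic zero as well. In that setting the trace splits a normal domain off every finite extension, so finite extensions appear unable to tell one normal singularity from another. We show that, once elements of small order are taken into account, they determine the multiplier ideal.

Let $(R,\frakm)$ be a Noetherian local domain with fraction field $K$, and let $R^+$ be its integral closure in an algebraic closure $\overline K$. We fix a valuation $v\colon R^+\to\RR_{\ge0}\cup\{\infty\}$ which is infinite only at $0$ and positive on $\frakm$. For an ideal $\frakc$, we write $v(\frakc)$ for the infimum of $v$ on $\frakc$. The following notion is taken from \cite{RSS}.

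\begin{definition}
An element of an $R^+$-module is \emph{almost zero} if its annihilator $\frakc$ has $v(\frakc)=0$. A module is almost zero if all its elements are.
\end{definition}

Almost zero modules are closed under subquotients, extensions, and direct limits. A map is an \emph{almost isomorphism} if its kernel and cokernel are almost zero.

\emph{Unless stated otherwise, $R$ is an excellent normal local domain of dimension $d\ge2$ which contains $\QQ$ and has a dualizing complex.} For example, $R$ may be complete, or a local ring of a complex variety. The module $H^d_\frakm(\omega_R)$ is the injective hull of $R/\frakm$, and orthogonality will refer to the pairing
\[
\omega_R\times H^d_\frakm(R)\longrightarrow H^d_\frakm(\omega_R)\,.
\]

A \emph{resolution} is a regular scheme $Y$, projective and birational over $R$. A \emph{divisor over $R$} is a prime divisor $E$ on some resolution, identified with its valuation $\ord_E$. For $\theta\in\omega_R$, let $\ld_\theta(E)$ be one plus the order along $E$ of $\theta$, viewed as a rational section of $\omega_Y$. The multiplier module of nonzero ideals $\fraka$ and $\frakb$, with rational exponents $s,t\ge0$, is
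\[
\calJ(\omega_R,\fraka^s\frakb^t)=\{\theta\in\omega_R:\ld_\theta(E)>s\ord_E\fraka+t\ord_E\frakb\ \text{ for all }E\}\,.
\]
It suffices to test the prime divisors on one log resolution. For an effective $\QQ$-divisor $D$ on $\Spec R$, not necessarily $\QQ$-Cartier, set
\[
\frakq_m=R(-\lceil mD\rceil)\qquad\text{and}\qquad J(D)=\bigcup_{m\ge1}\calJ(\omega_R,\frakq_m^{1/m})\,.
\]
The union is directed, so it equals one of its terms. Choose $0\ne\theta_0\in\omega_R$, with divisor $K_R$. For $0\ne h\in R$ we then have
\[
J(K_R+t\Div h)=\calJ(R,h^t)\,\theta_0\,,
\]
where $\calJ(R,h^t)$ is the multiplier ideal of de Fernex and Hacon \cite{dFH}. It is the usual multiplier ideal when $R$ is $\QQ$-Gorenstein. The ring $R$ is of \emph{klt type} if $\calJ(R)=R$; for varieties, this means that $(\Spec R,\Delta)$ is klt for some boundary $\Delta$.

Let $R^+(D)$ be the union of the modules $S(D)$, over the normal finite extensions $S\subseteq R^+$ on which $D$ becomes integral. Pullbacks of divisors are left out of the notation throughout. Our main result is the following.

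\begin{theorem}\label{thm:main}
Let $D$ be an effective $\QQ$-divisor on $\Spec R$. There exists $\epsilon_0>0$ such that the following are equivalent for each $\eta\in H^d_\frakm(R)$.
\begin{enumerate}
\item The image of $\eta$ in $H^d_\frakm(R^+(D))$ is almost zero.
\item This image is killed by some $c\in R^+$ with $v(c)<\epsilon_0$.
\item The element $\eta$ is orthogonal to $J(D)$.
\end{enumerate}
\end{theorem}

Since $J(0)=\Gamma(Y,\omega_Y)$, a Cohen-Macaulay ring $R$ has rational singularities if and only if no nonzero element of $H^d_\frakm(R)$ becomes almost zero in $H^d_\frakm(R^+)$. The canonical divisor gives a statement in which cohomology does not appear.

\begin{corollary}\label{cor:split}
Let $0\ne h\in R$, let $t\ge0$ be rational, and choose $h^t\in R^+$. For all sufficiently small $\epsilon>0$,
\[
\calJ(R,h^t)=\bigcap_{S,\,c}\ \{\phi(ch^t):\phi\in\Hom_R(S,R)\}\,,
\]
where $S\subseteq R^+$ runs over the finite extensions of $R[h^t]$, and $c$ over the elements of $S$ with $v(c)<\epsilon$.

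In particular, $R$ is of klt type if and only if there exists $\epsilon>0$ such that the map $R\to S$ with $1\mapsto c$ splits for every finite extension $S\subseteq R^+$ and every $c\in S$ with $v(c)<\epsilon$.
\end{corollary}

\begin{proof}
Write $H=H^d_\frakm(\omega_R)$ and $\calJ=\calJ(R,h^t)$, and let $I(S,c)$ be the ideal in braces. Since $H$ is injective, $H\otimes_RS=\Hom_R(\Hom_R(S,R),H)$. Hence $I(S,c)$ kills an element $\xi\in H$ if and only if $\xi\otimes ch^t=0$ in $H\otimes_RS$.

Take $D=K_R+t\Div h$. The map $\theta_0\colon H^d_\frakm(R)\to H$ is surjective. Also, $H^d_\frakm$ is unchanged by maps that are isomorphisms in codimension one, so multiplication by $h^t\theta_0$ identifies $H^d_\frakm(R^+(D))$ with $H\otimes_RR^+$. For $\epsilon\le\epsilon_0$, the theorem therefore says that $\calJ$ kills $\xi$ if and only if one of the ideals $I(S,c)$ does. The formula follows by Matlis duality.
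\end{proof}

We recall what was known. In positive characteristic, multipliers of small order define tight closure \cite{HH}, and test ideals of $\QQ$-Gorenstein rings are computed by finite covers \cite{BST}. The corresponding descriptions of multiplier ideals use either reduction modulo $p$, as in Smith \cite{Sm} and Hara \cite{Ha}, or regular alterations, as in \cite{BST}. Without the $\QQ$-Gorenstein hypothesis, McDonald \cite{Mc} characterized klt type by derived splittings through regular alterations, and Epstein, McDonald, R.G., and Schwede \cite{EMRS} realized $\calJ(R)$ as the test ideal of a closure operation built from canonical modules of such alterations. Ajit and Apsley \cite{AA} characterized klt type by a uniform lower bound on the $F$-signatures of the reductions.

For finite extensions in characteristic zero, \cite{RSS} produced small annihilators for the classes of nonnegative degree in $H^2_\frakm$ of a graded ring of dimension two. Brenner and St\"abler \cite{BS2} determined graded dagger closure in that dimension, and St\"abler \cite{St} treated certain section rings of abelian varieties. In the opposite direction, it is proved in \cite{BS1} that ideals of regular rings containing a field are dagger closed.

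We use resolution of singularities \cite{Hi} and the following results. We write $\ld_Y(E)$ for the log discrepancy of $E$ with respect to a resolution $Y$.
\begin{enumerate}
\item[(a)] Relative Kawamata--Viehweg vanishing holds over excellent $\QQ$-schemes with dualizing complexes \cite{Mu}. As in \cite[\S\S\,9.4, 9.6]{La}, it yields Nadel vanishing on resolutions, and Skoda's theorem
\[
\calJ(\omega_S,\frakc^j\frakb^t)=\frakc\,\calJ(\omega_S,\frakc^{j-1}\frakb^t)\qquad\text{for integers }j\ge d\,,
\]
where $S$ is a normal finite extension of $R$ or a local ring of a resolution.
\item[(b)] On a resolution $Y$, multiplier ideals are subadditive. Moreover, $\ord_E(h)\le\ld_Y(E)\ord_y(h)$ for $h\in R$ and any point $y$ in the closure of the center of $E$; see \cite{JM}.
\item[(c)] If $w$ is a divisorial valuation centered at the maximal ideal $\frakm$ of an excellent normal local domain, then $w\le C\ord_\frakm$ for a constant $C$. This is Izumi's theorem in the form given by Rees \cite{Re}.
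\item[(d)] For a graded family of $\frakm$-primary ideals $\fraka_n$ of $R$, the sequences $e(\fraka_n)/n^d$ and $d!\length(R/\fraka_n)/n^d$ converge to the same limit \cite{Cu}.
\end{enumerate}

\section{Examples}

Before turning to the proof, we show what the theorem says in three cases.

\begin{example}\label{ex:cone}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$, and let $R$ be the local ring at the vertex of $\bigoplus_nH^0(X,L^n)$. The total space of $L^{-1}$ resolves the cone, so $J(0)$ is generated by the part of the graded canonical module of positive degree. Hence an element of
\[
H^d_\frakm(R)=\bigoplus_nH^{d-1}(X,L^n)
\]
becomes almost zero in $H^d_\frakm(R^+)$ exactly when its components of negative degree vanish. For these rings, this is the assertion of \cite[Question~3.3]{RSS}, with $R^+$ in place of its graded subring, together with the converse.
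\end{example}

\begin{example}
In Example~\ref{ex:cone}, let $X$ be the blowup of $\PP^2$ at nine general points, and let $L$ be sufficiently ample. Then $R$ has rational singularities, so no nonzero element of $H^3_\frakm(R)$ becomes almost zero. The ring is not $\QQ$-Gorenstein. It is not of klt type either: by adjunction on the resolution above, a klt boundary would make $-K_X$ big, whereas $-K_X$ is nef with $K_X^2=0$. Thus the socle $H^2(X,\omega_X)$ of $H^3_\frakm(\omega_R)$ does have annihilators of arbitrarily small order.
\end{example}

\begin{example}
Let $R=\CC[[x,y]]$ and $h=x^3+y^3$. The rings $R[h^{1/n}]$ are normal and free over $R$, so $h^t$ generates a free summand of every finite extension containing it, as long as $t<1$. On the other hand, the computation in \cite[Example~2.4]{RSS} produces elements $c$ of arbitrarily small order with $ch^{2/3}\in(x,y)R^+$. Corollary~\ref{cor:split} explains this exponent and shows that it cannot be lowered: $2/3$ is the log canonical threshold of three concurrent lines.
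\end{example}

\section{Annihilators using multisections}

A \emph{model} is a normal integral scheme $Y$, projective and surjective over $R$, whose function field is a finite extension of $K$ in $\overline K$. Its fibers have dimension less than $d$, so $H^d(Y,-)$ vanishes on quasicoherent sheaves. The words ample and nef are meant relative to $R$.

Let $Y^+$ be the normalization of $Y$ in $\overline K$. A $\QQ$-divisor $M$ on $Y$ defines a sheaf $\calO_{Y^+}(M)$. Its cohomology $H^i(Y^+,M)$ is an $R^+$-module, and is the direct limit of the corresponding groups on the finite covers of $Y$. The same is true of $H^i_\frakm(Y^+,M)$, the cohomology with support in the closed fiber. A semiample $\QQ$-divisor becomes Cartier and globally generated on a finite cover, as one sees by taking roots of generating sections.

All our annihilators come from the next lemma. Multisections of a $\PP^1$-bundle were used for this purpose over curves in \cite{BS2}, and the polynomials of \cite{He} play a similar role. To control the multisection in higher dimension, we degenerate it to one whose equation has widely spaced exponents.

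\begin{lemma}\label{lem:H1}
If $L$ is a semiample $\QQ$-divisor on a model $Y$, then $H^1(Y^+,L)$ is almost zero.
\end{lemma}

\begin{proof}
After passing to a finite cover, $L$ is Cartier and globally generated, and a given class comes from $\xi\in H^1(Y,L)$. Choose a very ample divisor $A$ such that $A-L$ is nef and $H^1(Y,A+jL)=0$ for all $j\ge0$. The last condition is achieved by Serre vanishing on the relative spectrum of $\bigoplus_{j\ge0}\calO_Y(jL)$, which is projective over a polynomial ring over $R$. Since $Y$ is generically finite over $R$, we may take $A=-G$ with $G$ effective. Let $\zeta\in Y$ be the center of $v$, and let $\gamma$ be the value of a local equation of $G$ at $\zeta$. Given $n\ge1$, we find an annihilator of value $2\gamma/n$.

Let $\lambda$ be the coordinate on $\mathbb A^1$, and let
\[
0\longrightarrow\calO(L)\longrightarrow\calE\longrightarrow\calO\longrightarrow0
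\]
be the extension on $Y\times\mathbb A^1$ with class $\lambda\xi$. Let $P=\PP(\calE)$ be the bundle of rank one quotients. The map $z\colon\calO(L)\to\calO_P(1)$ vanishes along the section $T$ given by $\calE\to\calO$. Thus $\calO_P(1)=\calO(L+T)$ and $T|_T\sim-L$. Since $z$ extends to $\calE$, the class $\lambda\xi$ maps to zero in $H^1(P,L+T)$.

Choose integers $0=m_0<m_1<\dots<m_d=m$ with
\[
m_{j+1}-m_j\ge n(m_j+1)\,.
\]
General sections $g_j\in H^0(Y,A+m_jL)$ have no common zero, and satisfy $g_0(\zeta)\ne0$. At $\lambda=0$ the extension splits, and the summand $\calO$ gives a section $y$ of $\calO(1)$ with no zeros on $T$. Consider the section
\[
F_0=\sum_{j=0}^dg_jz^{m_j}y^{m-m_j}
\]
of $\calO(A)\otimes\calO(m)$ on $P_0$. Its zero scheme $W_0$ is finite over $Y$.

We claim that $A-nT$ is nef on $W_0$. Let $C$ be an integral curve in the closed fiber. If $C\subseteq T$, then $T\cdot C=-L\cdot C\le0$. Otherwise, let $j$ be least with $g_j|_C\ne0$. The equation $F_0|_C=0$ shows that $j<d$, and that $z^{m_{j+1}-m_j}$ divides $g_j$ at each point of $C\cap T$. Hence
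\[
(m_{j+1}-m_j)\,T\cdot C\le(A+m_jL)\cdot C\le(m_j+1)\,A\cdot C\,,
\]
which proves the claim. It follows that $2A-nT$ is ample on $W_0$.

The sheaf $\operatorname{Sym}^m\calE\otimes\calO(A)$ is filtered by the sheaves $\calO(A+jL)$, so it has no $H^1$. Therefore $F_0$ lifts to a section on $P$, with zero scheme $W$. Ampleness is an open condition, so for a general nonzero $\lambda\in\QQ$ the divisor $2A-nT$ is ample on $W_\lambda$. We may also assume that $W_\lambda$ misses the point of $T$ above $\zeta$. As $2A-nT$ is negative on the fibers of $P_\lambda\to Y$, the scheme $W_\lambda$ contains none of them, and is finite and surjective over $Y$.

Let $Y'$ be the normalization of a component of $W_\lambda$ dominating $Y$, and embed its function field in $\overline K$ over that of $Y$. The center $\zeta'$ of $v$ on $Y'$ does not lie on $T$. For some $N>0$, the ample ideal sheaf $\calO_{Y'}(-2NG-nNT)$ has a global section $b$ which generates it at $\zeta'$. Then $b\in R^+$ and $v(b)=2N\gamma$. The element $c=b^{1/nN}$ is a section of $\calO_{Y^+}(-T)$, so multiplication by $c$ on $\calO_{Y^+}(L)$ factors through $\calO_{Y^+}(L+T)$. Thus $c\xi=0$, and $v(c)=2\gamma/n$.
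\end{proof}

The \emph{normalized graph} of rational functions $t_1,\dots,t_r$ on $Y$ is the normalization of the closure of their graph in $Y\times(\PP^1)^r$. Suppose that $Y'\subseteq\PP^N_R$ is a model birational to $Y$, and take the $t_i$ to be all ratios of its nonzero coordinates. Wherever the $t_i$ are morphisms, these coordinates are locally totally ordered by divisibility. Hence the normalized graph dominates $Y'$, and when $Y'=Y$ it is finite over $(\PP^1_R)^r$.

\begin{proposition}\label{prop:vanish}
Let $Y$ be a model.
\begin{enumerate}
\item If $Y_1\to Y$ is a normalized graph and $M$ is $\QQ$-Cartier on $Y$, then
\[
H^i(Y^+,M)\longrightarrow H^i(Y_1^+,M)\quad\text{and}\quad H^i_\frakm(Y^+,M)\longrightarrow H^i_\frakm(Y_1^+,M)
\]
are almost isomorphisms for all $i$.
\item Let $L$ be semiample, and let $B_1,\dots,B_j$ be pullbacks of effective divisors under morphisms $Y\to\PP^1_\QQ$, where $j\ge0$. Then $H^i(Y^+,L-B_1-\dots-B_j)$ is almost zero for $i>j$.
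\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may treat one function at a time, so that $Y_1\to Y$ has fibers of dimension at most one. Let $V\subseteq Y$ be the nonvanishing locus of a section of an ample divisor $A$, with inverse image $V_1$ in $Y_1$. The module $H^i(V_1^+,M)$ equals $H^0(V^+,M)$ for $i=0$ by normality, and vanishes for $i\ge2$. For $i=1$ it is the direct limit of the modules $H^1(Y_1^+,M+nA)$, which is almost zero by Lemma~\ref{lem:H1}. A finite \v Cech cover by such sets $V$ shows that the cone of $R\Gamma(Y^+,M)\to R\Gamma(Y_1^+,M)$ has almost zero cohomology. This remains true after applying $R\Gamma_\frakm$.

(2) Each divisor $B$ of the given kind has a Koszul sequence
\begin{equation}\label{eq:koszul}
0\longrightarrow\calO(-B)\longrightarrow\calO^2\longrightarrow\calO(B)\longrightarrow0\,.
\end{equation}
Since $L+B$ is semiample, induction on $j$ reduces us to $j=0$. We now use induction on $i$, for all $Y$ and $L$; the case $i=1$ is Lemma~\ref{lem:H1}.

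Let $i\ge2$. After a finite cover, $L$ is Cartier and a given class comes from $\xi\in H^i(Y,L)$. By (1) we may assume that $Y$ is finite over $(\PP^1_R)^r$. Serre vanishing then gives effective divisors $B'_1,\dots,B'_r$, pulled back from the factors, with $H^i(Y,L+\sum B'_k)=0$. By \eqref{eq:koszul} and the inductive hypothesis, the map
\[
H^i(Y^+,L')\longrightarrow H^i(Y^+,L'+B'_k)^2
\]
has almost zero kernel whenever $L'$ is semiample. Applying these maps successively for $k=1,\dots,r$ sends $\xi$ to zero, so $\xi$ is almost zero.
\end{proof}

\section{Annihilators using intersection theory}

In this section we prove that (3) implies (1) in Theorem~\ref{thm:main}. If $D$ is $\QQ$-Cartier, it can be pulled back to a resolution and Proposition~\ref{prop:vanish}(1) suffices. In general the pullback must be replaced by the asymptotic orders
\[
\sigma(E)=\inf_m\frac{\ord_E\frakq_m}{m}=\lim_m\frac{\ord_E\frakq_m}{m}\,,
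\]
which need not be determined on any one resolution. The strategy is to measure the order of pole along $E$ that can be allowed while killing only almost zero classes. We show that this order satisfies a numerical inequality, and that the inequality forces it to be at least $\sigma(E)$.

Let $Y$ be a model with function field $K$, and let $M=\sum M_EE$ be an effective $\QQ$-divisor on $Y$. Set
\[
N(Y,M)=\ker\big(H^d_\frakm(R^+)\longrightarrow H^d_\frakm(Y^+,M)\big)\,.
\]
Let $S$ and $Y'$ be the normalizations of $R$ and $Y$ in a finite extension of $K$ in which $M$ becomes integral. By Grothendieck duality and local duality, $H^d_\frakm(S)\to H^d_\frakm(Y',M)$ is the Matlis dual of the inclusion
\[
\Gamma(Y',\omega_{Y'}(-M))=\bigcap_{E\subset Y}\omega_S(E,M_E)\subseteq\omega_S\,.
\]
Here $\omega_S(E,t)$ consists of the elements of $\omega_S$ of order at least $et$ along each divisor above $E$, where $e$ is the ramification index. All but finitely many terms of the intersection equal $\omega_S$.

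Define $N(E,t)\subseteq H^d_\frakm(R^+)$ to be the direct limit of the orthogonal complements $\omega_S(E,t)^\perp$, over those $S$ for which all the numbers $et$ are integers. These form a direct system because the trace preserves the order conditions. The module $N(E,t)$ depends only on $t$ and the valuation $\ord_E$, and increases with $t$. Since Matlis duality takes finite intersections to sums,
\begin{equation}\label{eq:sum}
N(Y,M)=\sum_{E\subset Y}N(E,M_E)\,.
\end{equation}

Let $\tilde N\subseteq H^d_\frakm(R^+)$ consist of the elements with almost zero image in $H^d_\frakm(R^+(D))$. The quotient by $\tilde N$ has no nonzero almost zero elements. Call $M$ \emph{negligible} if $N(Y,M)\subseteq\tilde N$. By Proposition~\ref{prop:vanish}(1), the pullback of a negligible $\QQ$-Cartier divisor $M$ to a normalized graph is negligible. Every divisor $E$ over $R$ appears on such a graph, so
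\begin{equation}\label{eq:pull}
N(E,\ord_EM)\subseteq\tilde N\qquad\text{for all }E\,.
\end{equation}
Taking $M=0$ on $\Spec R$ gives $N(E,0)\subseteq\tilde N$. We may therefore define
\[
u(E)=\sup\{t\in\QQ_{\ge0}:N(E,t)\subseteq\tilde N\}\in[0,\infty]\,.
\]
An effective $\RR$-divisor $U$ on a resolution $Y$ is \emph{bounded by $u$} if $U_E\le u(E)$ for all $E\subset Y$. By \eqref{eq:sum}, such a $U$ is a limit of negligible $\QQ$-divisors $M\le U$. Since $D$ is negligible on $\Spec R$, its strict transform is bounded by $u$. A divisor is \emph{vertical} if it is supported in the closed fiber.

\begin{proposition}\label{prop:super}
Let $U$ be a divisor on a resolution $Y$ which is bounded by $u$.
\begin{enumerate}
\item The pullback of $U$ to any higher resolution is bounded by $u$.
\item If $E\subset Y$ is a vertical prime divisor with $U_E=u(E)$, then
\[
U\cdot A_1\cdots A_{d-2}\cdot E\le0\qquad\text{for all nef }A_1,\dots,A_{d-2}\,.
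\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from \eqref{eq:pull}. For (2), suppose that the intersection number is positive. By continuity and scaling, we may assume that the $A_i$ are very ample. Choose a general pencil in each $|A_i|$, and pass to a higher resolution on which the pencils define morphisms to $\PP^1$. We keep the notation $Y$ for this resolution, $U$ for the pullback, and $E$ for the strict transform.

The curve cut on the original $E$ by the generic members of the pencils has no component in their base loci. It is therefore the birational image of the generic fiber of
\[
E\longrightarrow(\PP^1_{R/\frakm})^{d-2}\,,
\]
and $U$ has positive degree on this generic fiber. Choose a $\QQ$-divisor $U'$ which still has positive degree there, with $U-U'$ ample. A multiple of $U'$ has a nonzero section on the generic fiber. Hence a multiple of $(U'+B)|_E$ has a nonzero section, where $B=B_1+\dots+B_{d-2}$ and $B_i$ is a large multiple of a general fiber of the $i$-th pencil. Lifting a rational function from $E$ to $Y$, we obtain
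\[
\Gamma\sim_\QQ U'+B
\]
such that $E$ is not a component of $\Gamma$, and $\Gamma|_E$ is effective. The $\RR$-divisor $L=U+B-\Gamma$ is ample, and $L_E=u(E)$.

Pass again to a higher resolution, on which the positive and negative parts of the pullback of $\Gamma$ are disjoint. As $\Gamma|_E$ is effective, the negative part does not meet $E$. Subtract a small effective exceptional divisor from the pullback of $L$ to make it ample. We then have $L_E=u(E)$, and $L-B\le U$ in a neighborhood of $E$.

Now take a negligible $\QQ$-divisor $M$ close to $U$. Perturbing the coefficients of $L$, we find an ample $\QQ$-divisor $L'$ such that $t=L'_E>u(E)$ and
\[
L'-B\le M':=M+(t-M_E)E\qquad\text{in a neighborhood of }E\,.
\]
The sheaf $Q=\calO_{Y^+}(M')/\calO_{Y^+}(M)$ is supported above $E$, so this inequality defines a map $\calO_{Y^+}(L'-B)\to Q$. Its cokernel is supported above a proper closed subset of $E$, which has dimension at most $d-2$. Since $H^d(Y,-)=0$, the induced map
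\[
H^{d-1}(Y^+,L'-B)\longrightarrow H^{d-1}(Y^+,Q)=H^{d-1}_\frakm(Y^+,Q)
\]
is surjective. Its source is almost zero by Proposition~\ref{prop:vanish}(2). Consequently $H^d_\frakm(Y^+,M)\to H^d_\frakm(Y^+,M')$ has almost zero kernel, and $M'$ is negligible. This contradicts $t>u(E)$.
\end{proof}

For $\RR$-divisors $F_1,\dots,F_d$ on a resolution, at least one of them vertical, write
\[
\langle F_1,\dots,F_d\rangle=(-1)^{d-1}F_1\cdots F_d\,.
\]
Exponents inside the brackets denote repetition. For an $\frakm$-primary ideal $\fraka$, let $Z(\fraka)$ be the divisor that it defines on a sufficiently high resolution. This divisor is vertical and \emph{antinef}, meaning that its negative is nef, and $\langle Z(\fraka)^d\rangle=e(\fraka)$. We need two standard facts.

First, the bracket is nonnegative if $F_1$ is effective and vertical and the other entries are antinef. It is therefore monotone in vertical antinef entries. In particular, it stays bounded when such entries vary between $0$ and a fixed multiple of $Z(\frakm)$.

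Second, if $\Theta$ is a list of $d-2$ antinef divisors, the form $\langle-,-,\Theta\rangle$ is positive semidefinite on vertical divisors. This is Zariski's lemma: we have $\langle E,E',\Theta\rangle\le0$ for distinct vertical primes, while $\langle E,Z(\frakm),\Theta\rangle\ge0$, and every vertical prime occurs in $Z(\frakm)$.

The next lemma is a local form of the orthogonality theorem of Boucksom, Demailly, P\u aun, and Peternell \cite{BDPP}. As in their work, the proof rests on counting sections of a difference of nef divisors.

\begin{lemma}\label{lem:orth}
Let $G\ne0$ be an effective vertical integral divisor on a resolution $Y$. Set $\fraka_n=\Gamma(Y,\calO_Y(-nG))$ and $Z_n=Z(\fraka_n)/n$. Then
\[
\lim_{n\to\infty}\langle Z_n-G,Z_n^{d-1}\rangle=0\,.
\]
\end{lemma}

\begin{proof}
If $\frakm^\ell\subseteq\fraka_1$, then $G\le Z_n\le\ell Z(\frakm)$ for all $n$. By (d), the numbers
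\[
\delta_n=\frac{e(\fraka_n)}{n^d}-\lim_m\frac{d!\length(R/\fraka_m)}{m^d}
\]
tend to zero. Choose a very ample $A$ on $Y$ with $A-G$ globally generated. Fix $n\ge1$ and $r\ge2$, and work on a resolution $Y'\to Y$ where $Z=Z(\fraka_n)$ is defined. Put $F=Z-nG$, and take $A$ general in its linear system, so that it contains no component of $F$. We estimate
\[
\chi_m=h^0\big(\calO_{mF}(mF-mrZ)\big)
\]
in two ways as $m\to\infty$, where $h^0$ denotes the length of $H^0$.

The module $\bigoplus_mH^1(Y',-mZ)$ is finitely generated over the Rees algebra of $\fraka_n$ by \cite[3.3.2]{EGA}, so its $\frakm$-power torsion has length $O(m^{d-1})$ in degree $m$. Also $H^0(Y',mF-mrZ)\subseteq\fraka_{mrn}$, while $H^0(Y',-mrZ)$ is the integral closure of $\fraka_n^{mr}$. Hence
\[
\chi_m\le\frac{m^d}{d!}\,r^dn^d\delta_n+o(m^d)\,.
\]

Twisting by a globally generated line bundle does not decrease $h^0$, since a general section is a nonzerodivisor. As $mF-mrZ=-m(r-1)Z-mnG$, we get
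\begin{align*}
\chi_m&\ge h^0\big(\calO_{mF}(-m(r-1)Z-mnA)\big)\\
&\ge h^0\big(\calO_{mF}(-m(r-1)Z)\big)-h^0\big(\calO_{mF\cap mnA}(-m(r-1)Z)\big)\,.
\end{align*}
The first term is at least the colength of $\frakb_m=H^0(Y',-m(r-1)Z-mF)$ in $H^0(Y',-m(r-1)Z)$. By monotonicity,
\[
e(\frakb_m)/m^d\ge(r-1)^d\langle Z^d\rangle+(r-1)^{d-1}\langle F,Z^{d-1}\rangle\,.
\]
By (d), the first term is thus at least $(r-1)^{d-1}\langle F,Z^{d-1}\rangle m^d/d!+o(m^d)$.

Put $W=F\cap A$. The sheaf in the second term has a filtration with the $m^2n$ quotients
\[
\calO_W(-m(r-1)Z-jF-iA)\,,\qquad0\le j<m\,,\quad0\le i<mn\,.
\]
Each becomes $\calO_W(m(nA-rZ))$ after twisting by the globally generated divisor
\[
-(m-j)Z+jn(A-G)+((m-j)n+i)A\,.
\]
The second term is therefore at most
\[
\frac{m^dn}{(d-2)!}\,F\cdot A\cdot(nA-rZ)^{d-2}+o(m^d)\,.
\]
Since $0\le F\le Z\le n\ell Z(\frakm)$, this intersection number is $O(n^{d-1}r^{d-2})$. Comparing the estimates gives
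\[
0\le(r-1)^{d-1}\langle Z_n-G,Z_n^{d-1}\rangle\le r^d\delta_n+Cr^{d-2}\,,
\]
with $C$ independent of $n$ and $r$. Let $n\to\infty$, and then $r\to\infty$.
\end{proof}

The iterated Cauchy--Schwarz inequality in the next proof is modeled on B\l ocki's uniqueness argument for the Monge--Amp\`ere equation \cite{Bl}.

\begin{proposition}\label{prop:dominate}
We have $u(E_0)\ge\sigma(E_0)$ for every vertical divisor $E_0$ over $R$.
\end{proposition}

\begin{proof}
We use only Proposition~\ref{prop:super} and the fact that the strict transform of $D$ is bounded by $u$. These properties survive multiplying $u$ and $D$ by the same positive integer, so we may assume that $D$ is integral and nonzero. Fix a resolution $Y_0$ containing $E_0$, and let $\tilde D$ be the strict transform of $D$ on it. For $\ell\ge1$, let $G_\ell$ be the vertical divisor defined on a higher resolution by
\[
\frakg_\ell=\calO_{Y_0}(-\tilde D)+\frakm^\ell\calO_{Y_0}\,.
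\]
It is bounded by $u$, since $G_\ell\le\tilde D$.

Fix $\ell$ for the moment, and define $Z_n$ as in Lemma~\ref{lem:orth} with $G=G_\ell$. We first show that
\begin{equation}\label{eq:limsup}
\limsup_n\,\ord_{E_0}Z_n\le u(E_0)\,.
\end{equation}
Choose an $\frakm$-primary ideal whose divisor $Z_0$ has $\langle E_0,Z_0^{d-1}\rangle>0$. For instance, take elements of $\frakm$ of equal order along $E_0$ whose ratios generate the function field of $E_0$, and add a high power of $\frakm$.

On a resolution carrying all these divisors, let $U$ be the coefficientwise minimum of $Z_n$ and $u$, and put $P=Z_n-U$. Then $0\le P\le Z_n-G_\ell$, and $U_E=u(E)$ for each component $E$ of $P$. Set
\[
p_j=\langle P,Z_n^{d-1-j},Z_0^j\rangle\qquad\text{for }0\le j\le d-1\,.
\]
For $j\le d-2$, let $\Theta=(Z_n^{d-2-j},Z_0^j)$. Proposition~\ref{prop:super}(2) gives $\langle P,U,\Theta\rangle\ge0$, that is, $\langle P,P,\Theta\rangle\le p_j$. By Cauchy--Schwarz,
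\[
p_{j+1}^2=\langle P,Z_0,\Theta\rangle^2\le\langle P,P,\Theta\rangle\langle Z_0,Z_0,\Theta\rangle\le Cp_j\,,
\]
with $C$ independent of $n$. Lemma~\ref{lem:orth} shows that $p_0\to0$ as $n\to\infty$, and hence $p_{d-1}\to0$. Since $p_{d-1}\ge P_{E_0}\langle E_0,Z_0^{d-1}\rangle$, this proves \eqref{eq:limsup}.

It remains to let $\ell$ grow. Take a real number $s>u(E_0)$. By \eqref{eq:limsup}, for each $\ell$ there is a divisor $\Delta_\ell=\frac1n\Div(h)$, with $h\in R$, such that $\Delta_\ell\ge G_\ell$ and $\ord_{E_0}\Delta_\ell<s$. For $j\ge1$, Skoda's theorem on $Y_0$ gives
\[
\calJ\big(Y_0,(j+d)\Delta_\ell\big)\subseteq\calJ\big(Y_0,\frakg_\ell^{j+d}\big)\subseteq\frakg_\ell^j\subseteq\calO_{Y_0}(-j\tilde D)+\frakm^\ell\calO_{Y_0}\,.
\]
Fix a very ample $A$ on $Y_0$, and an effective divisor $G'$ with $\calO_{Y_0}(-G')\cong\omega_{Y_0}(dA)$. By Nadel vanishing and Castelnuovo--Mumford regularity, the leftmost ideal sheaf becomes globally generated after twisting by $-G'$. Thus there is an element $b_\ell\in R$ which is a section of the rightmost sheaf, with
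\[
\ord_{E_0}b_\ell\le(j+d)s+\ord_{E_0}G'\,.
\]

By the theorem on formal functions \cite[4.1.7]{EGA}, the $b_\ell$ tend $\frakm$-adically to zero in $H^0(\calO_{j\tilde D})$ as $\ell\to\infty$. By Artin--Rees, they tend to zero in its submodule $R/\frakq_j$. Since $\ord_{E_0}\frakm>0$, it follows that
\[
\ord_{E_0}\frakq_j\le(j+d)s+\ord_{E_0}G'\,.
\]
Dividing by $j$ and letting $j\to\infty$ gives $\sigma(E_0)\le s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(3)\Rightarrow(1)$]
Fix $0\ne g\in\frakq_1$ and a rational number $\epsilon>0$, and put
\[
N_\epsilon=\{\eta\in H^d_\frakm(R):g^\epsilon\eta\in\tilde N\}\,.
\]
As $\epsilon$ is arbitrary, it suffices to show that $J(D)^\perp\subseteq N_\epsilon$. By Matlis duality, we must show that each nonzero $\theta\in\omega_R\otimes\widehat R$ orthogonal to $N_\epsilon$ lies in $J(D)\otimes\widehat R$.

Let $M$ be negligible on a resolution $Y$, and put $M_\epsilon=\lfloor M+\epsilon\Div g\rfloor$. Multiplication by $g^\epsilon$ maps $\calO_Y(M_\epsilon)$ into $\calO_{Y^+}(M)$, so $N_\epsilon$ contains the kernel of $H^d_\frakm(R)\to H^d_\frakm(Y,M_\epsilon)$. Dually, $\theta$ is a section of $\omega_Y(-M_\epsilon)$ on $Y\otimes\widehat R$. This base change does not affect vertical divisors. Letting $Y$ and $M$ vary and using Proposition~\ref{prop:dominate}, we obtain
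\[
\ld_\theta(E)\ge u(E)+\epsilon\ord_Eg\ge(1+\epsilon)\sigma(E)\qquad\text{for all vertical }E\,.
\]
Taking $M=0$ on a fixed resolution $Y_0$ also gives $\ld_\theta(E)\ge\ld_{Y_0}(E)$.

We now approximate $\sigma$ uniformly, as in \cite{JM}. Choose $n$ with
\[
\rho:=\frac1{1+\epsilon}+\frac1n<1\,.
\]
For sufficiently divisible $m$, the ideal $\frakb=\calJ(Y_0,\frakq_m^{n/m})$ is independent of $m$. Subadditivity gives $\frakq_{nr}\calO_{Y_0}\subseteq\frakb^r$ for all $r$, so $\ord_E\frakb\le n\sigma(E)$. By the definition of $\frakb$,
\begin{equation}\label{eq:uniform}
\frac{\ord_E\frakq_m}{m}\le\frac{\ord_E\frakb+\ld_{Y_0}(E)}{n}\le\rho\ld_\theta(E)\qquad\text{for all vertical }E\,.
\end{equation}

Let $y$ be a closed point of a log resolution $Y$ of $\frakq_m$. Choose regular parameters $z_1,\dots,z_d$ at $y$ such that $\frakq_m$ is generated there by $\prod z_i^{a_i}$. Write $\theta$ as a function $\phi$ times a generator of $\omega_Y$. Apply \eqref{eq:uniform} to the monomial valuation giving $z_i$ weight $r$ and the other parameters weight one. Dividing by $r$ and letting $r\to\infty$, we get
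\[
a_i/m\le\rho\,(1+\ord_{z_i}\phi)<1+\ord_{z_i}\phi\,.
\]
Hence $\prod z_i^{\lfloor a_i/m\rfloor}$ divides $\phi$. This holds at every closed point $y$, so $\theta$ lies in $\calJ(\omega_R,\frakq_m^{1/m})\otimes\widehat R\subseteq J(D)\otimes\widehat R$.
\end{proof}

\section{A lower bound for annihilators}

Since (1) trivially implies (2), it remains to show that (2) implies (3). The annihilator of a class defined over $R$ is stable under conjugation, and this lets us return from $R^+$ to $R$.

\begin{lemma}\label{lem:norm}
Let $R$ be any normal Noetherian local domain with $K$ of characteristic zero. Let $S$ be its normalization in a finite Galois extension, let $0\ne c\in S$, and let $\frakc$ be the ideal generated by the conjugates of $c$. Then there exist $n\ge1$ and $0\ne h\in\frakc^n\cap R$ with
\[
\frac{\ord_\frakm h}{n}\le\frac{v(c)}{v(\frakm)}\,.
\]
\end{lemma}

\begin{proof}
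Let $n$ be the number of conjugates at which $v$ is least, and let $h$ be the $n$-th elementary symmetric function of all the conjugates. Exactly one term of $h$ has least value, so $v(h)\le n\,v(c)$. Finally, $v(h)\ge v(\frakm)\ord_\frakm h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(2)\Rightarrow(3)$]
Choose $m$ with $J(D)=\calJ(\omega_R,\frakq_m^{1/m})$, and a log resolution $Y$ of $\frakm\frakq_m$. Let $Z$ be the divisor of $\frakq_m$ on $Y$. The fractional part of $Z/m$ has normal crossing support and coefficients at most $1-1/m$. Hence each $\theta\in J(D)$ satisfies
\begin{equation}\label{eq:room}
\ld_\theta(E)\ge\frac{\ord_E\frakq_m}{m}+\frac{\ld_Y(E)}{m}\qquad\text{for all }E\,.
\end{equation}

We also need a uniform form of Izumi's theorem; compare \cite{BFJ}. There is a constant $C>0$ such that
\begin{equation}\label{eq:izumi}
\ord_Eh\le C\ord_\frakm(h)\ld_Y(E)\qquad\text{for all }E\text{ and all }0\ne h\in R\,.
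\end{equation}
Indeed, a closed point $y\in Y$ lies on one of the finitely many vertical primes $F\subset Y$. Put $a=\ord_Fh$. Then $\Div h-aF$ restricts on $F$ to an effective divisor linearly equivalent to $-aF|_F$. The multiplicity of this divisor at $y$ is at most its degree in a fixed projective embedding. Thus $\ord_yh$ is at most a fixed multiple of $a$, and \eqref{eq:izumi} follows from (b) and (c).

Set $\epsilon_0=v(\frakm)/(dmC)$, and suppose that $c$ kills the image of $\eta$, with $v(c)<\epsilon_0$. Take a normal finite extension $S$ with Galois fraction field $K'$, large enough that $c\in S$, that $D$ is integral on $S$, and that $c\eta=0$ in $H^d_\frakm(S(D))$. With $\frakc$, $n$, and $h$ as in Lemma~\ref{lem:norm}, we have $\frakc\eta=0$ in this module.

Let $\theta\in J(D)$, and let $\theta'\in\omega_S=\Hom_R(S,\omega_R)$ be the map $s\mapsto\operatorname{Tr}(s)\theta$. By \eqref{eq:room} and \eqref{eq:izumi},
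\[
\ld_\theta(E)>\frac{\ord_E\frakq_m}{m}+\frac dn\ord_Eh\qquad\text{for all }E\,.
\]
If a divisor $E'$ over $S$ lies above $E$ with ramification index $e$, then $\ld_{\theta'}(E')=e\ld_\theta(E)$, because ramification is tame. Since $h\in\frakc^n$, Skoda's theorem gives
\[
\theta'\in\calJ(\omega_S,\frakc^d\frakq_m^{1/m})=\frakc\,\calJ(\omega_S,\frakc^{d-1}\frakq_m^{1/m})\subseteq\frakc\,\omega_S(-D)\,.
\]
The pairing of $\omega_S(-D)$ with $\eta$ depends only on the image of $\eta$ in $H^d_\frakm(S(D))$, which is killed by $\frakc$. So $\theta'$ is orthogonal to $\eta$. The pairing of $\theta'$ with $\eta$ is $[K':K]$ times that of $\theta$ with $\eta$, and hence the latter vanishes as well.
\end{proof}

\section{Dagger closure}

Following Hochster and Huneke \cite{HH}, the \emph{dagger closure} of an ideal $I$ is
\[
I^\dagger=\{f\in R:v(IR^+:_{R^+}f)=0\}\,.
\]
They proposed it as a form of tight closure whose definition makes sense in every characteristic. Our first application supplies it with test elements, and extends the theorem of \cite{BS1} on regular rings, for the rings considered here.

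\begin{corollary}
Every ideal $I$ of $R$ satisfies $\calJ(R)\,I^\dagger\subseteq I$. In particular, if $R$ is of klt type, then all its ideals are dagger closed.
\end{corollary}

\begin{proof}
Let $f\in I^\dagger$ and $a\in\calJ(R)$. Choose a finite extension $S$, and $c\in S$ of small order, with $cf\in IS$. Corollary~\ref{cor:split} gives an $R$-linear map $\phi\colon S\to R$ with $\phi(c)=a$. Then $af=\phi(cf)\in I$.
\end{proof}

Hochster and Huneke point out that different valuations might give different closures, and their theorem excludes this in positive characteristic. The other cases are recorded as open in \cite{Pa}. We settle them by observing that the ideal of multipliers is stable under many more automorphisms than those fixing $R$. The passage from automorphisms to derivations at the end of the proof goes back to Seidenberg \cite{Se}.

\begin{theorem}\label{thm:dagger}
Let $R$ be any complete Noetherian local domain whose fraction field has characteristic zero, and let $I$ be an ideal of $R$.
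\begin{enumerate}
\item The ideal $I^\dagger$ does not depend on $v$.
\item If $R$ contains $\QQ$, then $I^\dagger R'\subseteq(IR')^\dagger$ for every homomorphism $R\to R'$ to a complete Noetherian local domain.
\end{enumerate}
\end{theorem}

\begin{proof}
Normalization does not change $R^+$, so we may assume that $R$ is normal. We may also assume that $0\ne I\ne R$. Let $f\in I^\dagger$, and put $\frakc=IR^+:_{R^+}f$. An automorphism of $R$ which is the identity modulo $I$ extends to $R^+$, and every extension preserves $\frakc$. It therefore preserves each ideal $\frakb_n=\frakc^n\cap R$.

Write $R$ as a finite extension of $A=V[[z_1,\dots,z_s]]$, where $V$ is a coefficient field or a Cohen ring with the same residue field as $R$. By Lemma~\ref{lem:norm}, there are nonzero elements $h\in\frakb_n$ with $\ord_\frakm(h)/n$ arbitrarily small. The norm $P\in A$ of $h$ also lies in $\frakb_n$. Its order $a=\ord_{\frakm_A}P$ is a fixed linear combination of divisorial valuations of $h$. By (c), the ratio $a/n$ can thus be made arbitrarily small.

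We next construct automorphisms. Let $y\in R$ generate $K$ over the fraction field of $A$, with minimal polynomial $F$ and discriminant $\Delta$. Then $\Delta R\subseteq A[y]$ and $\Delta\in F'(y)A[y]$. Choose $0\ne b\in I\cap\frakm_A^2$, and put $g=b\Delta^2$. For $\lambda\in V^s$, let $\gamma$ be the automorphism $z_i\mapsto z_i+\lambda_ig$ of $A$. After division by $b\Delta F'(y)$, the polynomial
\[
F^\gamma(y+b\Delta X)\in A[y][X]
\]
is congruent modulo $b$ to $X$ plus a constant. It therefore has a root in the complete ring $A[y]$, and $\gamma$ extends to an endomorphism of $A[y]$ which is the identity modulo $b\Delta$. This induces an automorphism of $K$, and hence of $R$. Applying it to $\Delta$ and to $\Delta r$ shows that $\gamma(r)\equiv r$ modulo $bR$ for all $r\in R$. Consequently
\begin{equation}\label{eq:taylor}
P(z+\lambda g)=\sum_\alpha\lambda^\alpha g^{|\alpha|}P_\alpha\in\frakb_n\,,\qquad\text{where }P_\alpha=\frac{\partial^\alpha P}{\alpha!}\in A\,.
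\end{equation}

Suppose first that $R$ contains $\QQ$. Modulo any power of $\frakm$, the sum is a polynomial in $\lambda\in\QQ^s$. Since $\frakb_n$ is closed, it contains every coefficient $g^{|\alpha|}P_\alpha$. One of the $P_\alpha$ with $|\alpha|=a$ is a unit. We have proved:
\begin{equation}\label{eq:fixed}
\text{there is }g\ne0\text{ in }R\text{ with }g^a\in\frakc^n\text{ for pairs }(a,n)\text{ with }a/n\to0\,.
\end{equation}
This implies that $v'(\frakc)=0$ for every valuation $v'$.

In mixed characteristic $p$, there is a multi-index $\beta$ such that $P_\beta(0)$ is a unit times $p^{a-|\beta|}$. Let $v'$ be a second valuation, positive on $\frakm$. The convergent expansion
\[
P_\beta(0)=\sum_{\alpha\ge\beta}\binom\alpha\beta P_\alpha\cdot(-z)^{\alpha-\beta}
\]
yields an $\alpha$ with $v'(P_\alpha)+|\alpha-\beta|\,v'(\frakm)\le a\,v'(p)$. Hence $v'(g^{|\alpha|}P_\alpha)\le Ca$, where $C$ depends only on $v'$ and $g$. Only finitely many coefficients in \eqref{eq:taylor} have least value. If the residue field is infinite, a general $\lambda$ therefore gives $v'(P(z+\lambda g))\le Ca$. If it is finite, choose $\lambda$ in a suitable finite unramified extension $V'$ of $V$, and make the same construction over the normal local domain $R\otimes_VV'\subseteq R^+$. In both cases $v'(\frakc)\le Ca/n$, so $v'(\frakc)=0$. This proves (1).

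For (2), note that \eqref{eq:fixed} is preserved by injective homomorphisms, since these extend to the absolute integral closures. It remains to treat $R'=R/\frakp$. By induction on dimension, normalizing at each step, we may assume that $\frakp$ has height one in the normal ring $R$. If $I\subseteq\frakp$, then $g^af^n\in I^nR^+$ with $a/n\to0$ forces $f\in\frakp$, and there is nothing more to prove.

Suppose that $I\not\subseteq\frakp$. Since $R_\frakp$ is regular, the Jacobian criterion for power series rings \cite[Theorem~30.10]{Ma} gives a derivation $\delta$ of $R$ with $\delta(\frakp)\not\subseteq\frakp$. Multiplying by an element outside $\frakp$, we arrange that $\delta(R)\subseteq I\cap\frakm^2$. Then $\exp\delta$ is an automorphism of $R$ which is the identity modulo $I$. It preserves $\frakb_n$, and so does its logarithm $\delta$.

Let $r=\ord_\frakp g$. Then $\delta^jg\in\frakp$ for $j<r$, while $g_1=\delta^rg\notin\frakp$. By the Leibniz rule, the element $\delta^{ra}(g^a)$ of $\frakb_n$ satisfies
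\[
\delta^{ra}(g^a)\equiv\frac{(ra)!}{(r!)^a}\,g_1^a\pmod{\frakp}\,.
\]
The quotient of $R^+$ by a prime above $\frakp$ is $(R/\frakp)^+$, and the image of $\frakc$ multiplies $f$ into $I(R/\frakp)^+$. Thus \eqref{eq:fixed} holds over $R/\frakp$ with $g_1$ in place of $g$.
\end{proof}

We have not proved persistence in mixed characteristic. Nor does Theorem~\ref{thm:main} determine the dagger closure of an arbitrary ideal. When $R$ is not of klt type, it kills the socle of $H^d_\frakm(\omega_R)$ by elements of arbitrarily small order, but the finitely generated submodule in which this happens may grow as the order shrinks. This leaves the following question.

\begin{question}
Let $R$ be a complete normal local domain containing $\QQ$ in which every ideal is dagger closed. Must $R$ be of klt type?
\end{question}

\end{document}
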